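\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title{Tangential maps and branched coverings of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57M12; 57R45, 57Q99, 53C35}
\keywords{Branched covering, branch set, degree, tangential map, stably parallelizable manifold}

\begin{abstract}
We turn a tangential map to the sphere into a branched covering with nonsingular branch set. It follows that every closed stably parallelizable manifold of dimension at least five is a simple covering of the sphere branched over a smooth submanifold. By cancelling a whole sheet in place of a fold, we also prove that every closed oriented PL $n$--manifold is an $n$--fold branched covering of the sphere.
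\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Alexander \cite{A}, every closed oriented PL $n$--manifold is a branched covering of $S^n$. His covering has many sheets and a very singular branch set. In low dimensions both defects can be cured. Hilden \cite{H} and Montesinos \cite{M1} showed that for $n=3$ three sheets and a knot suffice. For $n=4$, Piergallini \cite{P} obtained four sheets and an immersed surface, and Iori and Piergallini \cite{IP} obtained five sheets and an embedded one. Two old problems remain in higher dimensions. When can the branch set be chosen to be a submanifold? Do $n$ sheets always suffice?

Berstein and Edmonds \cite{BE1} found limits in both directions. The torus $T^n$ needs at least $n$ sheets, and some manifolds, such as the quaternionic projective plane, admit no covering of the sphere branched over a locally flat submanifold. The latter obstruction comes from the tangent bundle, so it says nothing about parallelizable manifolds; see also the discussion of ramified coverings in \cite{G}. To our knowledge, for $n\ge5$ the first problem was open for these manifolds, and in the second no bound depending only on $n$ was known.

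We solve the first problem for all stably parallelizable manifolds. The starting point is Okun's construction \cite{O}. If the tangent bundle becomes trivial when its structure group is extended from $K$ to $G_u$, then its classifying map lifts to a tangential map into $G_u/K$. For a locally symmetric space this happens on a finite cover, by a theorem of Deligne and Sullivan \cite{DS}. We use such a map, with $G_u/K=S^n$, as a first approximation to a covering. We prove that for $n\ge5$ it can be converted into a simple covering branched over a smooth submanifold, and that a variant with local degree three characterizes stable parallelizability (Theorem \ref{smooth}). The result applies to all homotopy spheres and to a finite cover of every closed hyperbolic manifold in these dimensions.

In this conversion, a ball mapped with the wrong orientation is cancelled against its copy in a new sheet. The opposite operation cancels a new sheet of the wrong orientation against balls in the old sheets. This solves the second problem in general: every closed connected oriented PL $n$--manifold is a simple $n$--fold covering of $S^n$ (Theorem \ref{degree}). The tangential map is needed only for the first theorem. We do not obtain both conclusions for the same covering, and we do not decide the first problem for manifolds which are not stably parallelizable.

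Several ingredients come from earlier work. Replacing a reversed ball by its complement is Alexander's trick, which Kapovich \cite{K} combined with immersion theory in dimension four. We combine it with the wrinkling theorem of Eliashberg and Mishachev \cite{EM}. Removing double points of a branch surface in pairs is the idea of \cite{IP}. We need a version in which the two branches belong to different coverings. We also use Montesinos' description of $2$--handles \cite{M2} and a colouring argument of Izmestiev, Klee and Novik \cite{IKN}.

Section \ref{PRE} fixes notation and states the results we quote, and Section \ref{EX} gives three examples. In Section \ref{TAN} we pass from a tangential map to a covering with immersed branch set. Section \ref{MOD} provides a four-dimensional model, which is used in Section \ref{NS} to remove the crossings. Sections \ref{REM} and \ref{DEG} deal with the degree.

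\section{Notation and preliminary results}\label{PRE}

Manifolds are compact and oriented. They are smooth in Sections \ref{TAN}--\ref{NS} and PL in Sections \ref{REM}--\ref{DEG}. We write $B^n$ for the unit ball and $D$ for the unit disc in $\mathbb C$. A map $\kappa\colon N\to V$ is tangential if $\kappa^*TV\cong TN$. For regular neighbourhoods and handles we refer to \cite{RS}.

\begin{Definition}
Let $f\colon X\to V$ be a PL map of $n$--manifolds, with $V$ connected and $f^{-1}(\partial V)=\partial X$. It is a \emph{branched covering} if, for some triangulations, it is simplicial and maps each $n$--simplex onto an $n$--simplex preserving orientation.
\end{Definition}

Such a map is an ordinary covering off the $(n-2)$--skeleton. Its local degree is a positive integer, constant on open simplices, and the local degrees in a fiber add up to the degree of $f$. At a boundary point the local degree is the same as that of $f|\partial X$. Points of local degree one are called unramified. The star of an unramified vertex is mapped isomorphically onto the star of its image. The image of the set of ramified points is the branch set. The covering is \emph{simple} if the meridians of the branch set act on the sheets by transpositions.

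In the smooth category we use an explicit normal form.

\begin{Definition}\label{type}
A smooth map $f\colon N\to V$ of closed $n$--manifolds is a \emph{covering of type $(k,e)$} if there are closed $(n-2)$--manifolds $R_1,\dots,R_k$, disjoint embeddings $\varphi_i\colon R_i\times D\to N$, and embeddings $\psi_i\colon R_i\times D\to V$, such that
$$f\varphi_i(u,z)=\psi_i(u,z^e)$$
and $f$ is an orientation preserving local diffeomorphism off $\bigcup\varphi_i(R_i\times0)$.
\end{Definition}

The $R_i$ may be disconnected or empty, and the images of the $\psi_i$ may overlap. For $k=1$ the branch set is a smooth orientable submanifold. A covering of type $(1,2)$ is moreover simple. As usual, a smooth submanifold of codimension two and a finite covering of its complement determine a smooth branched covering.

\begin{Theorem}[{\cite[Theorem 5.1]{O}}]\label{okun}
Let $\Gamma\backslash G/K$ be a closed locally symmetric space of noncompact type, with compact dual $G_u/K$. Then some finite cover of it has a tangential map to $G_u/K$.
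\end{Theorem}

The lifting argument in the proof of that theorem also gives the next lemma. The resulting map is the Gauss map of a stable framing.

\begin{Lemma}\label{lift}
A closed stably parallelizable $n$--manifold $N$ has a tangential map to $S^n$.
\end{Lemma}

\begin{proof}
The bundle $TN\oplus\R$ is stably trivial and has rank greater than $n$, so it is trivial. Thus the classifying map $N\to B\SO(n)$ becomes null-homotopic in $B\SO(n+1)$. Lifting a null-homotopy deforms it into the fiber $\SO(n+1)/\SO(n)=S^n$, whose inclusion classifies $TS^n$.
\end{proof}

The standard wrinkle is the map
$$w\colon\R^{n-1}\times\R\to\R^{n-1}\times\R,\qquad w(y,z)=\bigl(y,\ z^3+3(|y|^2-1)z\bigr).$$
It is singular exactly along $\partial B^n$. It maps $B^n$ homeomorphically, reversing orientation, onto the lens
$$L=\{(y,t):|y|\le1,\ |t|\le2(1-|y|^2)^{3/2}\}.$$
We use the equidimensional case of the wrinkling theorem.

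\begin{Theorem}[\cite{EM}]\label{wrinkle}
Suppose there is a tangential map $N\to V$ of closed $n$--manifolds, $n\ge2$. Then there are a smooth map $g\colon N\to V$ and finitely many disjoint open sets $U_i\subset N$ with the following properties. The map $g$ is a local diffeomorphism at all points outside the $U_i$. In suitable coordinates in the source and target, $g|U_i$ is the restriction of $w$ to a neighbourhood of $B^n$.
\end{Theorem}

\begin{Lemma}\label{scob}
Let $E$ be a contractible smooth $4$--manifold whose boundary is identified with $\partial B^4$, and let $C$ be a closed manifold of positive dimension. Then $C\times E$ is diffeomorphic to $C\times B^4$ relative to the boundary.
\end{Lemma}

\begin{proof}
The homotopy sphere $E\cup B^4$ bounds a contractible manifold, since $\Theta_4=0$ \cite{KM}. This is a simply connected $h$--cobordism from $E$ to $B^4$ relative to the boundary. Its product with $C$ has zero Whitehead torsion and dimension at least six, so the $s$--cobordism theorem applies.
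\end{proof}

\section{Examples}\label{EX}

The first example lists manifolds to which our first theorem applies. The other two are coverings needed in the proofs.

\begin{Example}\label{exsp}
Compact Lie groups, closed hypersurfaces of Euclidean space and homotopy spheres \cite{KM} are stably parallelizable. The compact dual of a real hyperbolic manifold is a sphere. If $G$ is a complex semisimple group, the compact dual of $\Gamma\backslash G/K$ is the Lie group $K$. By Theorem \ref{okun}, closed locally symmetric spaces of these two kinds have stably parallelizable finite covers.
\end{Example}

\begin{Example}\label{exp}
Let $e\ge2$ and $d=2e-1$. Consider the $d$--fold covering of $D$ branched over two interior points $a_+,a_-$ with monodromies
$$\xi=(1,\dots,e),\qquad\eta=(e,\dots,d).$$
The product $\xi\eta$ is a $d$--cycle, and the total space has Euler characteristic $d-2(e-1)=1$. So it is a disc, and we may view the covering as a smooth map $p_e\colon D\to D$ equal to $z^d$ near the boundary. Near each of its two critical points we fix charts, in the source and target, in which $p_e$ is $z^e$. We take them orientation preserving for $a_+$ and orientation reversing for $a_-$.

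If $e$ is odd, $\xi$ and $\eta$ generate the alternating group $\Alt_d$. Indeed, the conjugates of $\eta$ by powers of $\xi$ are the cycles $(i,e+1,\dots,d)$ with $i\le e$, so the group is $2$--transitive. It contains the $3$--cycle $[\xi,\eta]$, so Jordan's theorem applies. Since $d-e\ge2$, all $e$--cycles are conjugate in $\Alt_d$.
\end{Example}

\begin{Example}[compare \cite{M2}]\label{saddle}
Let $g\colon X\to S^n$ be a PL branched covering, $n\ge3$. Call a branch point \emph{ordinary} if near it the branch set is a flat $(n-2)$--plane whose meridian acts by a transposition. Let $\alpha$ be an arc which joins two ordinary points and otherwise misses the branch set. Suppose that two lifts of $\alpha$ have the same endpoints, so that they form a circle $\gamma$.

Over a regular neighbourhood $U$ of $\alpha$, the covering consists of trivial sheets and a double cover branched over two discs. Surgery along $\alpha$ replaces the discs by a tube $S^{n-3}\times[0,1]$. Take the double cover of $U\times[0,1]$ branched over the trace of this surgery, add the trivial sheets, and extend by $g\times\id$. This gives a branched covering of $S^n\times[0,1]$.

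Its total space is $X\times[0,1]$ with a $2$--handle attached along $\gamma$. To see this, write the trace as $\{s=0,\ t=q(x)\}$, where $(x,s)\in\R^{n-1}\times\R$, $t$ is the height, and $q=-x_1^2+x_2^2+\dots+x_{n-1}^2$. The double cover is $\zeta^2=t-q(x)+is$. On it the height $t=q(x)+\operatorname{Re}\zeta^2$ has one critical point, of index two, with descending circle $\gamma$.
\end{Example}

\section{From tangential maps to branched coverings}\label{TAN}

Here we replace each wrinkle by a sphere of ramification. It is important later that the local degree can be prescribed after the number of spheres is known.

\begin{Theorem}\label{immersed}
Let $N$ be a closed connected manifold of dimension $n\ge3$ with a tangential map to $S^n$. There is $k\ge1$ such that for every $e\ge2$ there is a covering $N\to S^n$ of type $(k,e)$.
\end{Theorem}

\begin{proof}
Take $g$ as in Theorem \ref{wrinkle}. Let $k$ be the number of wrinkles, or $1$ if there are none. The complement of the balls $B^n\subset U_i$ is connected, so after a reflection of $S^n$ we may assume that $g$ preserves orientation there.

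We treat each wrinkle separately. The lens $L$ has arbitrarily small neighbourhoods which are smooth balls. By the disc theorem, the target coordinates on such a ball extend to an identification of $S^n$ with $\R^n\cup\infty$. It therefore suffices to change $w$, in an arbitrarily small neighbourhood of $B^n$, to a map into $\R^n\cup\infty$ which is singular only along one $(n-2)$--sphere and has there the form of Definition \ref{type}.

The map $w$ commutes with $\mathrm O(n-1)$. Pass to the orbit spaces $H=\{(s,z):s\ge0\}$, where $s=|y|$, and $\bar H=H\cup\infty$. The ball becomes a half-disc $B^+$. The lens becomes a triangle $L^+$ with one side on $\partial\bar H$; its other sides are the two fold curves, which meet at the cusp $c=(1,0)$.

Let $\pi\colon\tilde H\to\bar H$ be the cyclic covering of degree $e-1$ branched at $c$. Choose a lift of $L^+$ to the disc $\tilde H$ and let $\Delta$ be the closure of its complement. Then $\Delta$ is a disc bounded by lifts of the two fold curves and an arc of $\partial\tilde H$. Choose a homeomorphism $h\colon B^+\to\Delta$ with $\pi h=w$ on the semicircle. Define $u\colon H\to\bar H$ to be $\pi h$ on $B^+$ and $w$ elsewhere.

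We have $u^{-1}(\partial\bar H)=\partial H$. Along a fold, the outside of $B^+$ is mapped to the side of the fold curve containing $L^+$, while the inside is now mapped to the other side. So $u$ is a local homeomorphism except at $(1,0)$. There $w$ has local degree $1$, and the replacement adds $e-1$ turns around $c$. Hence $u$ is topologically equivalent to $z^e$ near this point.

Double $u$ along the boundary, to get a map $\R^2\to S^2$ commuting with reflections. Pull back the smooth structure, using $e$--th roots as charts at the two branch points. The new structure is invariant under the reflection and agrees with the old one outside the unit disc. Smooth structures on a half-disc are unique relative to a neighbourhood of the semicircle, and collars are unique. So, after composing with an equivariant homeomorphism supported near the unit disc, we may assume that $u$ is smooth, equals $z^e$ in charts at the branch points, and is a local diffeomorphism elsewhere.

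Write $S^2\subset\R\times\R^2$ and $u=(a,b)$. Then $a$ is odd in $s$ and positive for $s>0$, and $b$ is even in $s$. The map
$$(y,z)\longmapsto\Bigl(\frac{a(|y|,z)}{|y|}\,y,\ b(|y|,z)\Bigr)\in S^n\subset\R^{n-1}\times\R^2$$
is smooth, because $a/s$ and $b$ are smooth even functions of $s$. On the axis $y=0$ it is a local diffeomorphism, since $\partial a/\partial s$ and $\partial b/\partial z$ do not vanish there. Off the axis it is $\id_{S^{n-2}}\times u$. This is the required modification of $w$.
\end{proof}

\section{Construction of the local model}\label{MOD}

In this section $e\ge3$ is odd, $d=2e-1$, and $Q=D\times D$. The branch sets of the coverings $p_e\times\id$ and $\id\times p_e$ of $Q$ meet in four points. We make them disjoint while keeping both total spaces contractible.

\begin{Definition}
An \emph{admissible surface} is a properly embedded oriented surface $F\subset Q$ together with an epimorphism $\rho\colon\pi_1(Q\setminus F)\to\Alt_d$, such that every meridian goes to an $e$--cycle and the total space $E(F)$ of the associated $d$--fold branched covering is contractible.
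\end{Definition}

Let $\beta$ be an arc which meets a surface exactly in its endpoints. To \emph{tube} the surface along $\beta$ is to replace small discs about the endpoints by a thin annulus around $\beta$, compatibly with the orientation. On the fundamental group of the complement this imposes one relation, which identifies the positive meridians at the two ends along $\beta$ (see \cite{Bo}).

\begin{Lemma}\label{tube}
Let $F$ be admissible, let $x,x'$ be distinct interior points of $F$, and let $S$ be an unknotted $2$--sphere in a small interior ball disjoint from $F$. There is a homotopy class of paths from $x$ to $x'$, with interior in $Q\setminus(F\cup S)$, such that tubing $F\cup S$ along any arc in this class gives an admissible surface $\tilde F$. The covering is unchanged near $\partial Q$.
\end{Lemma}

\begin{proof}
Put $\pi=\pi_1(Q\setminus F)$. Then $\pi_1(Q\setminus(F\cup S))=\pi*\langle t\rangle$, where $t$ is a meridian of $S$. Let $\mu,\mu'\in\pi$ be positive meridians at $x,x'$. We compose paths and permutations from left to right.

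Choose an $e$--cycle $\sigma$ whose support meets that of $\rho(\mu)$ in exactly $e-1$ letters, and set $\rho(t)=\sigma$. All $e$--cycles are conjugate in $\rho(\pi)$, so there is $v\in\pi$ for which $\rho$ respects the relation
\begin{equation}\label{rel}
\mu\,tv=tv\,\mu'.
\end{equation}
Take the class of paths determined by $tv$. Tubing along an arc $\beta$ in this class imposes \eqref{rel}, so $\rho$ descends to $\pi_1(Q\setminus\tilde F)$.

We claim that $\tilde E=E(\tilde F)$ is simply connected. Let $E_0$ be the part of $\tilde E$ lying over the complement of the small ball and of a neighbourhood of $\beta$. It is obtained from $E(F)$ by removing a regular neighbourhood of a $1$--complex, so it is connected and simply connected. It contains the $d$ lifts of the base point and the lifts of loops representing $\pi$.

Let $t_i$ be the lift of $t$ starting on the $i$--th sheet, closed up to a based loop in $E_0$. The $t_i$ generate $\pi_1(\tilde E)$. Since $t$ is a meridian, $t_i=1$ whenever $\sigma$ fixes $i$, and the product of the $t_i$ along the cycle $\sigma$ is $1$. Lifting \eqref{rel} from the $i$--th sheet gives $t_{i\rho(\mu)}=t_i$. So the $t_i$ with $i$ in the support of $\rho(\mu)$ are all equal. One of these letters is fixed by $\sigma$, so these $t_i$ are trivial. This accounts for all but one of the letters moved by $\sigma$, and the product relation kills the last generator.

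Adding the sphere and the tube does not change $\chi(F)$. Hence
$$\chi(\tilde E)=d-(e-1)\chi(\tilde F)=\chi(E(F))=1.$$
A simply connected $4$--manifold with nonempty connected boundary has $H_3=0$ and free $H_2$. Therefore $\tilde E$ is contractible.
\end{proof}

\begin{Lemma}\label{pair}
Let $F,F'$ be admissible surfaces which meet transversally in interior points, and let $x,x'$ be intersection points of opposite signs. Then the surfaces and their coverings can be changed away from $\partial Q$ so that they remain admissible and the points $x,x'$ disappear, with no new intersections.
\end{Lemma}

\begin{proof}
Choose unknotted spheres $S,S'$ in disjoint small balls missing $F\cup F'$. Choose short arcs in $F'$, namely $\delta$ from $x$ to a point $y$ and $\delta'$ from a point $y'$ to $x'$. Lemma \ref{tube} gives a class $c$ of paths from $x$ to $x'$ for $F\cup S$, and a class $c'$ of paths from $y$ to $y'$ for $F'\cup S'$.

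Take a path $\beta$ in $c'$ which also misses $F\cup S$. The group $\pi_1(Q\setminus(F\cup S))$ is generated by conjugates of small meridians. These can be represented by loops which miss $F'\cup S'$ and are null-homotopic in its complement. By inserting such loops in $\beta$ we arrange that $\delta\beta\delta'$ lies in $c$, while $\beta$ stays in $c'$. By general position $\beta$ is an embedded arc.

Tube $F'\cup S'$ along $\beta$, using a tube so thin that it misses $F\cup S$. The result $\tilde F'$ is admissible. It contains an arc $\alpha$ from $x$ to $x'$ which runs once along the tube and belongs to $c$. Now tube $F\cup S$ along $\alpha$, using the normal circle bundle of $\tilde F'$ restricted to $\alpha$. This respects orientations because $x$ and $x'$ have opposite signs. The result is admissible, and it meets $\tilde F'$ only in the other intersection points.
\end{proof}

\begin{Theorem}\label{model}
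There are branched coverings $f_i\colon E_i\to Q$, $i=1,2$, with the following properties.
\begin{enumerate}
\item The manifolds $E_i$ are contractible.
\item Near $\partial Q$ we have $f_1=p_e\times\id$ and $f_2=\id\times p_e$.
\item The branch sets are disjoint smooth surfaces $F_1,F_2$.
\item The ramified points of $f_i$ form a copy of $F_i$. In suitable tubular neighbourhoods $F_i\times D$, upstairs and downstairs, $f_i(u,z)=(u,z^e)$. Near $\partial Q$ these neighbourhoods are given by the charts of Example \ref{exp}, rescaled if necessary.
\end{enumerate}
\end{Theorem}

\begin{proof}
The charts of Example \ref{exp} co-orient, and so orient, the surfaces $\{a_+,a_-\}\times D$ and $D\times\{a_+,a_-\}$. These surfaces are admissible, and they have two positive and two negative intersection points. Two applications of Lemma \ref{pair} give (1)--(3).

Each meridian has a single nontrivial cycle, so the surface of ramified points maps diffeomorphically to $F_i$. Its normal bundle is oriented, and the charts trivialize it near the boundary compatibly with this orientation. On each component, the obstruction to extending the trivialization is the relative Euler number. This is $1/e$ times the corresponding number downstairs. Since $Q$ is a ball, the latter is the linking number of the boundary of the component with its push-off. It is zero, because all the circles involved bound disjoint parallel discs. So the trivialization extends. Together with its $e$--th power it gives the neighbourhoods in (4).
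\end{proof}

\section{Nonsingular branch set in the stably parallelizable case}\label{NS}

We now apply the model along the crossings. Each step merges two of the families $R_i$, at the cost of roughly halving the local degree.

\begin{Lemma}\label{merge}
Let $n\ge5$, $k\ge2$, and let $e\ge3$ be odd. If there is a covering $f\colon N\to V$ of type $(k,2e-1)$, then there is one of type $(k-1,e)$.
\end{Lemma}

\begin{proof}
Put $d=2e-1$. We may shrink the tubes of Definition \ref{type}. Also, if $h$ is a diffeomorphism supported in the interior of $\psi_i(R_i\times D)$, we may replace $\psi_i$ by $h\psi_i$, and $f$ by $hf$ on $\varphi_i(R_i\times D)$. Using these operations, make $\psi_1(R_1\times0)$ and $\psi_2(R_2\times0)$ transverse. Their intersection $C$ is a closed $(n-4)$--manifold, and the two framings trivialize its normal bundle.

By uniqueness of tubular neighbourhoods we may further assume that the images of $\psi_1$ and $\psi_2$ meet exactly in a block $C\times D\times D$. Here the first factor $D$ is the fiber coordinate of $\psi_1$, and the second is that of $\psi_2$.

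On every tube $\varphi_i(R_i\times D)$ replace $z^d$ by $p_e(z)$. This does not change $f$ near the boundary of the tube. It replaces $R_i$ by two parallel copies of local degree $e$ with disjoint images, which we count as one family.

Over the block, the first tube contains a copy of $C\times Q$ mapped by $\id\times p_e\times\id$. The second tube contains a copy mapped by $\id\times\id\times p_e$. Replace these by $C\times E_1$ and $C\times E_2$, mapped by $\id\times f_1$ and $\id\times f_2$. By Theorem \ref{model}(2) the maps fit together. By Theorem \ref{model}(1) and Lemma \ref{scob}, the new total space is diffeomorphic to $N$.

The ramified points in the first two tubes now form a closed submanifold on which the map is injective. Outside the block this holds because the two tubes have disjoint images, and inside it holds by Theorem \ref{model}(3). By Theorem \ref{model}(4) the map has the required normal form along this submanifold. So the first two families have become one.
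\end{proof}

\begin{Theorem}\label{smooth}
For a closed connected oriented smooth manifold $N$ of dimension $n\ge5$ the following are equivalent.
\begin{enumerate}
\item $N$ is stably parallelizable.
\item There is a tangential map $N\to S^n$.
\item There is a covering $N\to S^n$ of type $(1,3)$.
\end{enumerate}
If they hold, $N$ is a simple covering of $S^n$ branched over a smooth closed orientable submanifold of codimension two.
\end{Theorem}

\begin{proof}
Lemma \ref{lift} shows that (1) implies (2). Assume (2), and take $k$ from Theorem \ref{immersed}. There is a covering of type $(k,2^k+1)$. For $j\ge2$, Lemma \ref{merge} turns type $(j,2^j+1)$ into type $(j-1,2^{j-1}+1)$. After $k-1$ steps we reach type $(1,3)$.

Assume (3). Off the ramified points, $df\oplus\id$ is an isomorphism of $TN\oplus\R$ with the trivial bundle $f^*(TS^n\oplus\R)$. On $R_1\times\partial D$ it is $\id_{TR_1}\oplus3z^2\oplus1$. The loop $z\mapsto3z^2\oplus1$ is null-homotopic in $\mathrm{GL}^+(3,\R)$, so this isomorphism extends over $R_1\times D$. This proves (1).

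Finally, replacing $z^3$ by $p_2(z)$ turns type $(1,3)$ into type $(1,2)$.
\end{proof}

\begin{Corollary}
Let $X$ be a closed locally symmetric space of noncompact type and dimension $n\ge5$ whose compact dual is stably parallelizable. Then a finite cover of $X$ is a simple covering of $S^n$ branched over a smooth submanifold.
\end{Corollary}

\begin{proof}
Combine Theorems \ref{okun} and \ref{smooth}.
\end{proof}

This covers the spaces in Example \ref{exsp}. For coverings of type $(1,3)$ the finite cover cannot be omitted, since there are closed orientable hyperbolic manifolds which are not stably parallelizable; see \cite{BRR}.

\section{Removal of a sheet}\label{REM}

From now on everything is PL. For a branched covering $f\colon X\to V$ of degree $d$ and a point $y\in V$, let $r_f(y)$ be $d$ minus the number of unramified points over $y$.

\begin{Definition}
The covering $f$ is \emph{thin} if $\dim\{r_f\ge c\}\le\dim V-c$ for all $c\ge1$, where negative dimension means that the set is empty.
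\end{Definition}

If $f$ is simplicial and $\dim V=n$, this says that $r_f\le n-k$ on every open $k$--simplex. In particular thin coverings are simple.

\begin{Lemma}\label{select}
Let $f\colon X\to S^n$ be thin of degree $d\ge n+1$. There are triangulations for which $f$ is simplicial, and an unramified vertex $\tilde v$ over each vertex $v$ of $S^n$, such that no two of the vertices $\tilde v$ are adjacent.
\end{Lemma}

\begin{proof}
Make $f$ simplicial. We subdivide the simplices $\sigma$ of $S^n$, and select the vertices $\tilde v$, in order of increasing $k=\dim\sigma$. By thinness, $\sigma$ has at least $d-(n-k)\ge k+1$ lifts with unramified interior. Call these lifts colours, and number them $0,1,2,\dots$. For $k=0$ select any of them.

Let $k>0$. For a vertex $v$ of the subdivided boundary, $\tilde v$ lies in exactly one lift of $\sigma$, and this lift is a colour. For adjacent $v$ and $v'$, the vertices $\tilde v$ and $\tilde v'$ are adjacent exactly when their colours agree. So $\partial\sigma$ is properly coloured, and we must extend this to a proper colouring of a subdivision of $\sigma$. We recall the argument of \cite{IKN}.

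Cone $\partial\sigma$ from a vertex of colour $0$. Call a $j$--simplex \emph{dull} if all its colours are less than $j$. A dull simplex repeats a colour, so it does not lie in $\partial\sigma$. Every monochromatic edge has colour $0$, so it is dull.

Let $\tau$ be a maximal dull simplex, of dimension $j$. Perform a stellar subdivision at $\tau$, giving the new vertex the colour $j$. By maximality, every nonempty simplex $\lambda$ of the link of $\tau$ has a colour which is at least $\dim(\tau*\lambda)$. In particular all vertices of the link have colour greater than $j$, so no monochromatic edge is created. A new simplex is the join of the new vertex, a proper face of $\tau$, and a simplex $\lambda$ of the link, where the last two may be empty. Its dimension is at most $\dim(\tau*\lambda)$, and it has a colour at least this large. So it is not dull. Thus the number of dull simplices drops. When none are left, the colouring is proper.
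\end{proof}

\begin{Theorem}\label{remove}
Let $n\ge3$, let $X$ be closed and connected, and let $f\colon X\to S^n$ be thin of degree $d\ge n+1$. There is a thin covering $W\to S^n\times[0,3]$ with the following properties.
\begin{enumerate}
\item Over $S^n\times0$ it is $f$.
\item Over $S^n\times3$ it is the disjoint union of the identity of $S^n$ and a thin covering $f''\colon X''\to S^n$ of degree $d-1$.
\item Capping off this copy of $S^n$ with a ball turns $W$ into $X\times[0,1]$.
\end{enumerate}
In particular $X''$ is PL homeomorphic to $X$.
\end{Theorem}

\begin{proof}
Let $T$ be the triangulation of $S^n$ from Lemma \ref{select}, and let $m$ be its number of vertices. The dual cell $D_v$ of a vertex $v$ consists of the points whose barycentric coordinate at $v$ is maximal. The dual cells $\tilde D_v$ of the vertices $\tilde v$ are pairwise disjoint balls. They consist of unramified points, and $f$ maps $\tilde D_v$ homeomorphically onto $D_v$.

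\emph{Step 1: splitting off a sheet.} Put
$$X_0=X\setminus\bigcup\operatorname{int}\tilde D_v,\qquad Z=\bigcup\partial D_v,\qquad X'=X_0\cup_fZ,$$
where the gluing is along $\partial X_0$. Then $f$ induces $f'\colon X'\to S^n$. Form $W_1$ from $X\times[0,1]$ and $(X'\sqcup S^n)\times[1,2]$ by gluing at level $1$, using the maps $X_0\to X'$ and $\tilde D_v\to D_v$. It has a natural map to $S^n\times[0,2]$.

We check that $W_1$ is a manifold and determine its handles. Cap off the end $S^n\times2$, so that the piece $S^n\times[1,2]$ becomes a ball $\Omega$, and call the result $\hat W_1$. Put $Y=X\times[0,1]\cup X_0\times[1,2]$. This is a copy of $X\times[0,1]$, and its upper boundary contains the disjoint $n$--balls
$$\Delta_v=\tilde D_v\times1\ \cup\ \partial\tilde D_v\times[1,2].$$
The space $\hat W_1$ is $Y$ glued along the $\Delta_v$ to $\Omega\cup Z\times[1,2]$.

View $\Omega\cup Z\times[1,2]$ inside the ball $\Omega^+$ obtained by adding an outer collar $S^n\times[1,2]$ to $\Omega$. The rest of $\Omega^+$ consists of the blocks $D_v\times[1,2]$, each attached along a copy of $\Delta_v$. Let $Y_v$ be a small regular neighbourhood of $\Delta_v$ in $Y$. It is a ball. The identification of $\Delta_v$ with its copy extends to a homeomorphism $Y_v\to D_v\times[1,2]$ taking the frontier of $Y_v$ to a ball in $\operatorname{int}D_v\times2$. Hence the part
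$$\Omega\ \cup\ Z\times[1,2]\ \cup\ \bigcup Y_v$$
of $\hat W_1$ is homeomorphic to $\Omega^+$. The closure of its complement is a copy of $X\times[0,1]$, and the two meet in $m$ disjoint $n$--balls.

So $\hat W_1$ is $X\times[0,1]$ with one $0$--handle and $m$ $1$--handles. The belt sphere $\Sigma_v\subset X'$ of the $v$--th $1$--handle is a parallel copy of $\partial\tilde D_v$ in $X_0$, as close to it as we wish. Along each face of codimension one we have glued pieces lying over opposite sides of that face. Thus $W_1\to S^n\times[0,2]$ and $f'$ are branched coverings, and $f'$ has degree $d-1$.

Both are thin. Indeed, the points $y$ of an open $k$--simplex of $T$ which lie in exactly $i+1$ dual cells form a set of dimension $k-i$. Only $i+1$ points of the fiber over such a $y$ are affected by the gluing. Therefore
$$r_{f'}(y)\le r_f(y)+i\le n-(k-i).$$
Similarly, at $(y,1)$ the function $r$ of $W_1$ is at most $r_f(y)+i+1\le n+1-(k-i)$. Away from level $1$ the covering is a product.

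\emph{Step 2: paths which avoid the balls.} Let $a\ne b$ be points of $\operatorname{int}X_0$ over an interior point $y$ of an $n$--simplex. We claim that there is a path from $y$ to an interior point of an $(n-2)$--simplex, otherwise missing the $(n-2)$--skeleton, whose lifts from $a$ and $b$ stay in $\operatorname{int}X_0$ and have a common endpoint.

The monodromy group of $f$ is transitive and generated by transpositions, so it is the full symmetric group. Hence there is a sequence of $n$--simplices, consecutive ones sharing a facet, along which the sheets of $a$ and $b$ continue to two simplices with a common ramified $(n-2)$--face.

Let $\sigma$ be a simplex of the sequence. Each of its two lifts contains at most one selected vertex. So we have to avoid the cells $D_v$ for at most two vertices $v$ of $\sigma$. The allowed part of $\sigma$ is open in $\sigma$. Its intersection with the interior of $\sigma$ is connected, as one sees by decreasing the barycentric coordinates at the forbidden vertices. Each facet has $n\ge3$ vertices, so it has an allowed interior point, and whether such a point is allowed depends only on the two lifts of the facet. The final $(n-2)$--face is allowed, because its common lift is ramified and so misses all $\tilde D_v$. This proves the claim.

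\emph{Step 3: cancelling the handles.} Choose a spanning tree in the $1$--skeleton of $T$. For each edge $uv$ of the tree, take a short segment crossing $D_u\cap D_v$ transversally at a generic point. One lift of this segment to $X'$ crosses $Z$. Since $d\ge3$, another lift lies in $\operatorname{int}X_0$. At both ends of the segment the two lifts lie in $\operatorname{int}X_0$, so we can prolong it by Step 2. We get a path $\alpha_{uv}$ with two lifts to $X'$ forming a loop $\gamma_{uv}$, which meets $Z$ just once.

As $n\ge3$, general position makes the $\alpha_{uv}$ disjoint arcs which end at ordinary branch points of $f'$ and otherwise miss its branch set. If the belt spheres are close enough to $Z$, then $\gamma_{uv}$ meets each of $\Sigma_u$ and $\Sigma_v$ transversally once and misses the others.

Over $S^n\times[2,3]$, apply Example \ref{saddle} to all these arcs, and continue the identity sheet as a product. This covering and its upper end are thin, since near the arcs $r$ is at most $2$ and is supported in codimension two. Let $W$ be its union with $W_1$. After capping off, $W$ is $\hat W_1$ with $2$--handles attached along the $\gamma_{uv}$.

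If $v$ is a leaf of the tree, $\Sigma_v$ meets the attaching circles in a single point. So the $v$--th $1$--handle cancels against a $2$--handle, without affecting the other handles. Remove this leaf and repeat. At the end one $1$--handle remains, and it cancels the $0$--handle. This proves (3).
\end{proof}

\section{Degree $n$ in the general case}\label{DEG}

It remains to find one thin covering for each manifold. We get it by applying Theorem \ref{remove} to the links in Alexander's covering.

\begin{Lemma}\label{extend}
For $j\ge2$, every thin covering $g\colon S^{j-1}\to S^{j-1}$ extends to a thin covering $B^j\to B^j$.
\end{Lemma}

\begin{proof}
Let $c$ be the degree of $g$. Homeomorphisms of spheres extend over balls by coning. So it suffices to extend a covering equivalent to $g$, with total space any ball.

For $j=2$ use the covering $h_c\colon B^2\to B^2$ with $c-1$ branch points and monodromies $(1,2),\dots,(c-1,c)$. For $j=3$ the covering $g$ is simple. By the L\"uroth--Clebsch theorem (see \cite{BE2}), any two simple coverings $S^2\to S^2$ of the same degree are equivalent. So $g$ is equivalent to the boundary of the thin covering $h_c\times\id_{[0,1]}$.

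Let $j\ge4$ and use induction on $c$. If $c\le j$, the cone on $g$ is thin. If $c>j$, apply Theorem \ref{remove} over a collar of $\partial B^j$. Over the inner ball, fill in the identity sheet by the identity, and fill in $f''$ by induction. By Theorem \ref{remove}(3) the total space is a ball with a collar attached, hence a ball.
\end{proof}

\begin{Lemma}\label{gp}
Let $g_1,\dots,g_l$ be thin coverings of $B^j$ whose disjoint union restricts to a thin covering of $\partial B^j$. After composing the $g_i$ with homeomorphisms of $B^j$ fixed on the boundary, their disjoint union is thin.
\end{Lemma}

\begin{proof}
The function $r$ is additive under disjoint union, so by induction we may take $l=2$. Put $P_a=\{r_{g_1}\ge a\}$ and $P'_b=\{r_{g_2}\ge b\}$. View $B^j$ as a convex polytope. Triangulate it so that the $P_a$ are subcomplexes and every simplex not in the boundary has an interior vertex. A small generic displacement of the interior vertices defines a homeomorphism after which
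$$\dim\bigl(P_a\cap P'_b\cap\operatorname{int}B^j\bigr)\le(j-a)+(j-b)-j=j-a-b$$
for all $a,b$. This is the required bound in the interior. On the boundary it holds by hypothesis.
\end{proof}

\begin{Theorem}\label{degree}
Every closed connected oriented PL manifold $N$ of dimension $n\ge2$ is a simple PL branched covering of $S^n$ of degree $n$.
\end{Theorem}

\begin{proof}
For $n=2$ take a hyperelliptic covering. Let $n\ge3$. Label the vertices of a barycentric subdivision of $N$ by dimension. Map each $n$--simplex, according to its orientation, to one of the two halves of the double of the standard simplex. This is Alexander's covering $f_0\colon N\to S^n$. Its degree is half the number of $n$--simplices, which exceeds $n$.

Subdivide so that $f_0$ is simplicial, and pass to the dual cell decompositions. The preimage of a dual $j$--cell of $S^n$ is a disjoint union of dual $j$--cells of $N$. Each is mapped onto it by a branched covering, and we orient the cells accordingly. We construct a new map $f$ by induction on skeleta. It takes each cell to the same cell as $f_0$ does, and over each closed cell of $S^n$ it is a thin covering. On cells of dimension at most one, $f_0$ is a homeomorphism and we keep it.

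Let $V$ be a $j$--cell of $S^n$, $j\ge2$, and let $V_1,\dots,V_l$ be the cells over it. The map already constructed is a branched covering $\bigsqcup\partial V_i\to\partial V$. Cells lying over the same cell are disjoint, so the local degree at a point can be computed in any closed cell containing it. Hence this covering is thin, and so is each of its components. Extend over each $V_i$ by Lemma \ref{extend}, and then apply Lemma \ref{gp}. This completes the induction.

The resulting covering $f\colon N\to S^n$ is thin and has the same degree as $f_0$. As long as the degree is at least $n+1$, Theorem \ref{remove} lowers it by one, preserving thinness and the manifold $N$. We end with a thin, and therefore simple, covering of degree $n$.
\end{proof}

By the result of \cite{BE1} on the torus, the number $n$ in Theorem \ref{degree} cannot be lowered in any dimension.

\end{document}
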